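\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\ppp{\mathfrak{p}}
\newcommand\N{\mathfrak{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title[Rational points on general cubic surfaces]{Counting rational points on general cubic surfaces}
\author{Claude}
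\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that almost every smooth cubic surface over a number field has $O(B^{7/5})$ rational points of height at most $B$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$ and a smooth cubic surface $X\subset\PP^3_K$. Write $U$ for the complement of its $27$ lines and $H$ for the exponential Weil height relative to $K$, and put
\[
N_{K,H}(U,B):=\sharp\{x\in U(K): H(x)\le B\}.
\]
If $X(K)\neq\emptyset$, the conjecture of Manin \cite{FMT} and Peyre \cite{Peyre} predicts that
\[
N_{K,H}(U,B)\sim cB(\log B)^{\rho-1},
\]
where $\rho$ is the rank of $\Pic X$.

Lower bounds of this order are available when $X$ has suitable rational lines, by work of Slater and Swinnerton-Dyer \cite{SSD}, Frei and Sofos \cite{FS}, and Frei, Loughran and Sofos \cite{FLS}. The known upper bounds are much further from the prediction. For surfaces over $\QQ$ with three coplanar rational lines, Heath-Brown \cite{HB97} obtained the exponent $4/3+\epsilon$; see \cite{Broberg,BSJ} for number fields. A typical cubic surface has no rational line, and none of these results applies to it. For such surfaces over $\QQ$, Heath-Brown \cite{HB98} reached $4/3+\epsilon$ under a hypothesis on ranks of elliptic curves. Without hypotheses, the determinant method gave $52/27+\epsilon$ in \cite{HB02}. Salberger lowered this to $\sqrt3+\epsilon$ in \cite{Sal23} and to $12/7+\epsilon$ in \cite{Sal15}; see \cite[\S5]{BV} for a recent use of his bound.

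Our main result removes more than four fifths of the gap between the unconditional exponent $12/7$ and the conditional exponent $4/3$, and it does so over every number field.

\begin{theorem}\label{thm:all}
Let $K$ be any number field. For every smooth cubic surface $X$ over $K$ whose coefficients lie outside a certain thin subset of $\PP^{19}(K)$, and hence for $100\%$ of cubic surfaces, we have
\[
N_{K,H}(U,B)\ll B^{7/5},
\]
with an implied constant depending only on $X$ and $K$.
\end{theorem}

This falls short of Manin's conjecture, and also of the exponent $4/3$. Unlike Salberger's bound, it is not uniform in $X$.

The Galois group of $K$ acts on the lines through a subgroup of the Weyl group $W(E_6)$. By \cite{Harris} and Hilbert's irreducibility theorem, the surfaces for which this subgroup is proper form a thin set. Theorem \ref{thm:all} therefore follows from the next statement.

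\begin{theorem}\label{thm:weyl}
Let $X$ be a smooth cubic surface over a number field $K$, and suppose that the Galois group acts on its lines as $W(E_6)$. Then, for all $\epsilon>0$,
\[
N_{K,H}(U,B)\ll_\epsilon B^{\theta+\epsilon},\qquad\text{where }\theta=\frac{1483}{1062}=1.3964\ldots.
\]
\end{theorem}

For the proof we pass to universal torsors, as in \cite{Sal98}. This lifts the points to points of height $O(B^{1/3})$ on an eightfold $V\subset\PP^{26}$, where we apply the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB02}. Three further ingredients are needed.

The first is an inequality that accounts, within a single determinant, for points that cluster on subvarieties of every dimension. Its proof borrows from Salberger \cite{Sal23} the idea of changing one auxiliary prime at a time, and it uses the Brunn--Minkowski inequality as in the theory of Okounkov bodies \cite{LM}. The second concerns the mean order of vanishing of forms at a point, an invariant that also underlies \cite{FW,MR,Sal15}. We show that a general point of $V$ lies on a family of lines parameterized by a curve of genus $3$ and degree $10$, and that this forces the mean order to be large. The third is that the Galois action prevents $V$ from having $K$-subvarieties of small degree, other than lines. The projective geometry of the analogous variety for quartic del Pezzo surfaces was used for a different purpose by Tschinkel and Zhang \cite{TZ}.

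The determinant inequality is established in Section \ref{sec:prelim}. Section \ref{sec:lift} describes $V$ and its lines, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:weyl}. Implied constants may always depend on $K$, on the ambient variety, and on the small parameters $\epsilon$ and $\eta$.

\section{Preliminaries}\label{sec:prelim}

By a \emph{$K$-variety} we mean a geometrically integral closed subvariety $Y\subset\PP^N_K$. We write $R_n(Y)$ for the part of degree $n$ of its homogeneous coordinate ring, and $h_Y(n)$ for the dimension of $R_n(Y)$. If $Y$ has dimension $j$ and bounded degree, then $h_Y(n)\sim n^j\deg Y/j!$ uniformly in $Y$, and $Y(K)$ occupies $O(\N\ppp^j)$ residue classes modulo a prime ideal $\ppp$.

Let $x\in Y(K)$, with coordinates that are primitive at $\ppp$. We call $\ppp$ \emph{good} for $(Y,x)$ if there are $N-j$ forms with $\ppp$-integral coefficients that vanish on $Y$ and whose Jacobian matrix at $x$ has rank $N-j$ modulo $\ppp$. Otherwise $\ppp$ is \emph{bad}. For a nonsingular point $x$ of $Y$, put
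\[
\Sigma_n(Y,x):=\sum_{m\ge1}\dim\{f\in R_n(Y):\ord_xf\ge m\}.
\]
We say that $Y$ has \emph{mean order at least $\sigma$} if $\Sigma_n(Y,x)\ge(\sigma-o(1))\,nh_Y(n)$ as $n\to\infty$, uniformly in $x$.

\begin{lemma}[Local divisibility]\label{lem:local}
Let $j=\dim Y\ge1$ and let $\ppp$ be good for $(Y,x)$. Take $\varrho$ points of $Y(K)$ congruent to $x$ modulo $\ppp$, with coordinates primitive at $\ppp$, and form the matrix of the monomials of degree $n$ at these points. Every $\varrho\times\varrho$ minor has $\ppp$-adic valuation at least
\[
\frac{j}{j+1}\,\varrho\,(j!\varrho)^{1/j}-O_j(\varrho).
\]
If $\varrho=h_Y(n)$, the valuation is also at least $\Sigma_n(Y,x)$.
\end{lemma}

\begin{proof}
By Hensel's lemma, the affine coordinates of the points are given by power series over $\OO_\ppp$ in $j$ variables. These variables take values in $\ppp\OO_\ppp$ and vanish at $x$. Expanding a minor, we see that its valuation is at least the sum of the degrees of the first $\varrho$ monomials in $j$ variables. This is the first claim.

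For the second, we may suppose that the monomials in the minor form a basis of $R_n(Y)$. Their $\OO_\ppp$-span has a basis adapted to the filtration by $\ord_x$, and the column of a basis element $f$ is divisible by $\ppp^{\ord_xf}$.
\end{proof}

\begin{lemma}[Growth of linear systems]\label{lem:growth}
Let $Y$ be a $K$-variety of dimension $j\ge1$ and degree $d$, and let $W\subset R_l(Y)$ be a nonzero subspace. For $e\ge d+j$ we have
\[
\big(j!\dim (W\cdot R_e(Y))\big)^{1/j}\ge(j!\dim W)^{1/j}+d^{1/j}(e-d-j).
\]
\end{lemma}

\begin{proof}
Choose coordinates so that $(x_0:\dots:x_j)$ is a finite map $Y\to\PP^j$. By Hilbert's irreducibility theorem, we can arrange that the fibre over $(1:0:\dots:0)$ is one reduced closed point, whose residue field $K_1$ has degree $d$. Dividing by powers of $x_0$, we expand forms in the completed local ring $K_1[[u_1,\dots,u_j]]$, where $u_i=x_i/x_0$.

Let $A\subset\ZZ_{\ge0}^j$ be the set of lowest exponents of nonzero elements of $W$ in the graded lexicographic order. Then $\dim W\le d\,\sharp A$. Let $A'\subset\ZZ_{\ge0}^j$ be the set of vectors with sum at most $e-d$. Forms of degree $d$ take every value in $K_1$ at our point. Hence every exponent in $A+A'$ occurs in $W\cdot R_e(Y)$ with every nonzero leading coefficient in $K_1$, and $\dim (W\cdot R_e(Y))\ge d\,\sharp(A+A')$.

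If $\Delta$ is the standard simplex, then $A+A'+[0,1]^j$ contains $A+[0,1]^j+(e-d-j)\Delta$. The Brunn--Minkowski inequality now gives the lemma.
\end{proof}

We come to our main analytic tool. Informally, $P^{q_j}$ below is the size of the modulus at which a typical residue class becomes confined to dimension less than $j$.

\begin{lemma}[The determinant inequality]\label{lem:det}
Let $V$ be a $K$-variety of dimension $r$ and mean order at least $\sigma$, and let $D_1,\dots,D_{r-1}>0$. For an unbounded sequence of $P$, let $\cS=\cS_P\subset V(K)$ be a set of at least $P^s$ points of height at most $P$. Suppose that, for $1\le j<r$, every $K$-variety in $V$ of dimension $j$ and degree less than $D_j^j$ contains $O(1)$ points of $\cS$.

Then there are real numbers $q_1\ge\dots\ge q_r\ge0$ with $q_1+\dots+q_r\ge s$ such that, with $\delta_j:=q_j-q_{j+1}$,
\begin{equation}\label{eq:top}
(r+1)\sigma q_r+\sum_{j<r}jD_j\delta_j\le r+1,
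\end{equation}
and
\begin{equation}\label{eq:face}
kD_kq_k+\sum_{j<k}jD_j\delta_j\le k+1\qquad\text{whenever $k<r$ and $\delta_k>0$.}
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and put $z:=P^\eta$ and $M:=\lceil3/\eta\rceil$. Let $\cP$ be the set of prime ideals with norm in $[z,2z]$. The \emph{cell} of $\omega=(x,\ppp_1,\dots,\ppp_m)\in\cS\times\cP^m$ is the list of the pairs $(\ppp_i,\,x\bmod\ppp_i)$. ``Almost all'' will mean outside a subset of $\cS\times\cP^m$ whose density tends to $0$ as $P\to\infty$.

\smallskip\noindent\emph{Step 1: a chain of subvarieties.}
For $m=0,1,\dots,M$ in turn, we pass to a subsequence of $P$ and choose the following data:
\begin{itemize}
\item a set $\cE_m\subset\cS\times\cP^m$ of density $\gg1$, contained in $\cE_{m-1}\times\cP$ if $m\ge1$;
\item an integer $j_m$ and, for each cell, a $K$-variety $Y_m\subset V$ of dimension $j_m$ and bounded degree, such that $x\in Y_m$ for all $\omega\in\cE_m$.
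\end{itemize}
Among all such choices, including that of the subsequence, we take one with $j_m$ minimal. Clearly $j_m\le j_{m-1}$.

The $K$-points of a closed set of bounded degree lie on boundedly many $K$-varieties of bounded degree inside it. To see this, repeatedly intersect any geometric component not defined over $K$ with a conjugate. Minimality therefore gives the following property.
\begin{itemize}
\item[$(*)$] If to each cell we attach a closed set $Z$ of bounded degree and of dimension less than $j_m$, then $x\notin Z$ for almost all $\omega\in\cE_m$.
\end{itemize}
Before going on to stage $m+1$, we use $(*)$ to remove a negligible part of $\cE_m$, after which the following hold on all of $\cE_m$:
\begin{itemize}
\item the primes $\ppp_i$ are distinct, $Y_m\subset Y_{m-1}$ if $m\ge1$, and $x$ is nonsingular on $Y_m$;
\item $\deg Y_m\ge D_{j_m}^{j_m}$ if $1\le j_m<r$;
\item a form of degree $\deg Y_m$ that vanishes on $Y_m\cap\cS$ vanishes on $Y_m$.
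\end{itemize}
By the last property and Cramer's rule, the forms of degree $\deg Y_m$ vanishing on $Y_m$ have a basis of height $P^{O(1)}$. They cut out $Y_m$ as a scheme at its nonsingular points \cite{Mumford}. A nonzero Jacobian minor then shows that only $O(1)$ primes in $\cP$ are bad for $(Y_m,x)$.

Two distinct points of $\cS$ cannot be congruent modulo an ideal of norm at least $P^3$, so $j_M=0$. For fixed primes, each cell occurring in $\cE_m$ has $O(z^{j_m})$ extensions occurring in $\cE_{m+1}$. Hence $\sharp\cS\ll z^{j_0+\dots+j_M}$. Setting
\[
q_j:=\eta\,\sharp\{0\le m\le M:j_m\ge j\},
\]
we obtain $q_1+\dots+q_r\ge s$.

\smallskip\noindent\emph{Step 2: good primes.}
Call $m<M$ \emph{steady} if $j_{m+1}=j_m\ge1$. We claim that, for steady $m$ and almost all $\omega\in\cE_m$, all of $\ppp_1,\dots,\ppp_m$ are good for $(Y_m,x)$.

If not, then along a subsequence some $\ppp_i$, with $i$ fixed, is bad on a set $\cE'\subset\cE_m$ of density at least $\kappa>0$. Given $(\omega,\ppp_{m+1})$, let $\omega'$ arise from $\omega$ on replacing $\ppp_i$ by $\ppp_{m+1}$. By the Cauchy--Schwarz inequality, both $\omega$ and $\omega'$ lie in $\cE'$ for a set of $(\omega,\ppp_{m+1})$ of density at least $\kappa^2$. If $Y_m(\omega)=Y_m(\omega')$, then $\ppp_{m+1}$ is one of the $O(1)$ bad primes for $(Y_m(\omega),x)$, which happens with density $o(1)$. Otherwise $x$ lies in $Y_m(\omega)\cap Y_m(\omega')$. This set has dimension less than $j_m$ and depends only on the cell of $(\omega,\ppp_{m+1})$, contrary to the minimality of $j_{m+1}$.

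Let $\cE$ be the set of elements of $\cE_M$ whose truncations satisfy the claim at every steady stage. It still has density $\gg1$.

\smallskip\noindent\emph{Step 3: a tree of cells.}
Fix a large integer $e$ and let $n:=e^2$. Call a cell of stage $M$ \emph{full} if it is the cell of an element of $\cE$. Call a cell $a$ of stage $m<M$ full if every form of degree $n$ that vanishes on $Y_{m+1}(b)$, for all full cells $b$ extending $a$, vanishes on $Y_m(a)$. The same is then true in all degrees $l\le n$.

If the cell of $\omega\in\cE$ is full at stage $m+1$ but not at stage $m$, then $x$ lies on a proper hypersurface section of $Y_m$ that depends only on the latter cell. By $(*)$ and downward induction, almost all $\omega\in\cE$ have full cells at every stage.

Let $m_0$ be the last steady stage with a given dimension $j_{m_0}=k$, so that $q_k=\eta(m_0+2)$. Take a full cell of stage $m_0$, with variety $Y$, and form the tree of its successive full extensions. The leaves are points of $\cS$. Order the children of each node arbitrarily, and order each level lexicographically.

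For a node $a$ of stage $m$ and for $l\le n$, consider the forms of degree $l$ that vanish on $Y_m(b)$ for all nodes $b<a$ of stage $m$. Let $\varrho_a(l)$ be the dimension of their image in $R_l(Y_m(a))$. Fullness gives
\begin{equation}\label{eq:sum}
\sum_{a\text{ of stage }m}\varrho_a(l)=h_Y(l)\qquad(l\le n).
\end{equation}
Run through the leaves in order and select each one that imposes a new condition on forms of degree $n$. This selects $h:=h_Y(n)$ points and, by fullness again, exactly $\varrho_a(n)$ of them lie below the node $a$. Evaluating a monomial basis of $R_n(Y)$ at these points gives a nonzero determinant.

\smallskip\noindent\emph{Step 4: divisibility of the determinant.}
Let $m>m_0$ be steady and $j:=j_m$. For nodes $a$ of stage $m$, put $t_a(l):=(j!\varrho_a(l))^{1/j}$. The forms defining $\varrho_a$ make up an ideal, so Lemma \ref{lem:growth} yields
\[
t_a(l+e)^{j+1}\ge t_a(l)^{j+1}+(j+1)!\,D_j\,(e-O(1))\,\varrho_a(l).
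\]
We sum over $a$ and over $l=e,2e,\dots,n-e$, and use \eqref{eq:sum}. As $e\to\infty$, we find that
\[
\sum_a\frac{j}{j+1}\,\varrho_a(n)\,t_a(n)=\frac{j}{(j+1)!}\sum_at_a(n)^{j+1}\ge\Big(\frac{jD_j}{k+1}-o(1)\Big)nh.
\]
Now apply Lemma \ref{lem:local} to the rows below each such node $a$, at the last prime of $a$. The primes along a branch are distinct. Thus different nodes with the same last prime govern disjoint sets of rows, and their contributions add up by Laplace expansion.

Lemma \ref{lem:local} also applies to all $h$ rows at each of the $m_0$ primes of the root. Each contributes a valuation of at least $(\sigma_k-o(1))nh$, where $\sigma_r:=\sigma$ and $\sigma_k:=kD_k/(k+1)$ for $k<r$.

By the product formula, the ideal formed by all these contributions has norm $O_n(P^{nh})$. Letting first $P$ and then $e$ tend to infinity, we get
\[
\eta m_0\sigma_k+\eta\sum_{\substack{m>m_0\\ m\text{ steady}}}\frac{j_mD_{j_m}}{k+1}\le1.
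\]
For each positive dimension at most one stage is not steady. The last inequality is therefore \eqref{eq:top} if $k=r$, and \eqref{eq:face} if $k<r$, up to an error bounded by $\eta$ times a constant depending only on $r$, $\sigma$ and the $D_j$.

Finally let $\eta\to0$ along a sequence for which the $q_j$ converge. We obtain \eqref{eq:face} whenever $\delta_k>0$, and \eqref{eq:top} if $q_r>0$. If $q_r=0$, then \eqref{eq:top} is either trivial or follows from \eqref{eq:face} for the largest $k$ with $q_k>0$.
\end{proof}

\section{Lifting the cubic surface to an eightfold}\label{sec:lift}

From now on $X$ is as in Theorem \ref{thm:weyl}, and we may assume that $X(K)\ne\emptyset$. Then $\Pic X=\ZZ K_X$. Moreover $U(K)=X(K)$, because a rational point on one line would lie on all of them. We use freely the classical facts about the lines $E_1,\dots,E_{27}$ of $\overline X$, for which see \cite[Chapters 8 and 9]{Dol}. The planes through $E_i$ give a conic bundle $\pi_i:\overline X\to\PP^1$ with fibre class $-K_X-E_i$.

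Let $\TT$ be the torus with character group $\Pic\overline X$, and let $\cT\to X$ be a universal torsor \cite{CTS}. The ring $K[\cT]$ is a $K$-form of the Cox ring
\[
\bigoplus_{D\in\Pic\overline X}H^0(\overline X,D),
\]
which we grade by $\deg D=-K_X\cdot D$. The Cox ring has dimension $9$ and is generated by sections $e_1,\dots,e_{27}$ cutting out the lines \cite{BaPo}. It is factorial \cite{EKW}, and it is Gorenstein with canonical module generated in degree $3$ \cite{Popov,HK}. Put
\[
V:=\Proj K[\cT]\subset\PP^{26}_K.
\]
The Galois group permutes the hyperplanes $e_i=0$ as it permutes the lines.

The coordinates of $\PP^3$ are cubic forms on $V$. The complement $V^\circ$ of their common zeros is $\cT/\mathbb G_m$, and they define a torsor $\pi:V^\circ\to X$ under $\TT/\mathbb G_m$. The open set $V_0:=\pi^{-1}(U)$ is given by $e_1\cdots e_{27}\ne0$.

Every effective class on $\overline X$ is uniquely the sum of a nef class, which has the same number of sections, and of multiples of mutually skew lines orthogonal to it. This gives
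\begin{gather*}
h_V(1)=27,\qquad h_V(2)=27+216+27\cdot2=297,\\
h_V(3)=27+432+720+270\cdot2+72\cdot3+4=1939.
\end{gather*}
By the Gorenstein property, the numerator of the Hilbert series over $(1-t)^9$ is palindromic of degree $6$. Its coefficients are therefore $1,18,90,154,90,18,1$, and
\begin{equation}\label{eq:degree}
\dim V=8,\qquad\deg V=372.
\end{equation}

\begin{lemma}[Heights of the lifts]\label{lem:heights}
There are finitely many universal torsors such that each $x\in X(K)$ is the image of a point $p\in V_0(K)$, for one of them, with $H(p)\ll H(x)^{1/3}$.
\end{lemma}

\begin{proof}
Choose a finite set $S$ of places, containing the infinite ones, such that $\TT$ and $\cT\to X$ extend to a torus and a torsor over a proper $\OO_S$-model of $X$. The group $H^1(\OO_S,\TT)$ is finite. Hence, after replacing $\cT$ by one of finitely many twists, $x$ lifts to a point $\xi\in\cT(\OO_S)$.

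For $v\in S$, the image of $\cT(K_v)$ in $X(K_v)$ is open and closed, so $\cT(K_v)$ is compact modulo $\TT(K_v)$. The $K$-rational characters of $\TT$ have rank one. By Dirichlet's unit theorem for tori \cite[Chapter 5]{PR}, the group $\prod_{v\in S}\TT(K_v)$ is therefore compact modulo $\TT(\OO_S)\cdot\RR_{>0}$, where $\RR_{>0}$ acts through the grading at the infinite places.

After multiplying $\xi$ by an element of $\TT(\OO_S)$, we may thus assume that $\lambda^{-1}\xi$ lies in a fixed compact subset of $\prod_{v\in S}\cT(K_v)$, for some $\lambda>0$. Neither the coordinates of $\PP^{26}$ nor those of $\PP^3$ have a common zero on $\cT$. The image $p$ of $\xi$ therefore satisfies $H(p)\asymp\lambda^{[K:\QQ]}$, while $H(x)\asymp\lambda^{3[K:\QQ]}$.
\end{proof}

In the next lemma we work over $\CC$. The curve that it describes is a variety of minimal rational tangents in the sense of Hwang and Mok \cite{HM}.

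\begin{lemma}[The lines through a point]\label{lem:lines}
Let $p\in V$ be general. There is a smooth linearly normal curve $\cC\subset\PP(T_pV)=\PP^7$, of genus $3$ and degree $10$, whose general point is the direction of a line through $p$ contained in $V^\circ$.
\end{lemma}

\begin{proof}
Let $x:=\pi(p)$, and scale the $e_i$ so that $p=(1:\dots:1)$. Projection from $x$ makes the blow-up of $X$ at $x$ a double plane. Its ramification curve $\cC$ is smooth of genus $3$ and has intersection number $2$ with each $E_i$. A point of $\cC$ corresponds to a line cutting out a cycle $x+2y$ on $X$, and we denote it by $y$.

Let $\Theta$ be the pull-back of the tangent bundle of $X$ to $\cC$, and let $\tau_0\subset\Theta$ be the line subbundle given by the directions of these lines. No $y\in\cC$ lies on two of the $E_i$, because $x$ lies on no tritangent plane. Hence $\tau_i:=\ker d\pi_i$ is a line subbundle of $\Theta$ for each $i$.

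We claim that $\tau_i\ne\tau_0$ at every $y$. Otherwise the line cutting out $x+2y$ would be tangent at $y$ to a fibre of $\pi_i$. It would then lie in the plane of that fibre and meet $E_i$ at $x$, which is impossible. So we can define $\lambda_i:\Theta\to\tau_0$ as the projection along $\tau_i$. Let $\ell_y\subset\PP^{26}$ be the image of
\[
\phi_y:\PP(\Theta_y)\to\PP^{26},\qquad v\mapsto(\lambda_1(v):\dots:\lambda_{27}(v)).
\]
It contains $p=\phi_y(\tau_0)$.

For general $y$, sending a tangent direction at $y$ to the residual intersection point is a morphism $\PP(\Theta_y)\to X$. Its image is the tangent plane section, and the pull-back of $E_i$ is the single point $\tau_i$. The pull-back of $\cT$ to $\Theta_y\smallsetminus\{0\}$ is trivial. Hence this morphism lifts to $V^\circ$, with $e_i$ becoming a linear form that vanishes on $\tau_i$. Translating by $\TT$, we can make the lift send $\tau_0$ to $p$, and then it equals $\phi_y$. Thus $\ell_y\subset V^\circ$ for general $y$. By continuity, for every $y$ we have $\ell_y\subset V$, and $\pi(\phi_y(v))$ is the residual point for general $v$.

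View $T_pV$ inside $\CC^{27}/\CC(1,\dots,1)$. The direction of $\ell_y$ is given by the differences $\lambda_i-\lambda_j$, which are sections of $A:=\Hom(\Theta/\tau_0,\tau_0)$. If $E_i$ and $E_j$ are skew, then $(\pi_i,\pi_j)$ is the contraction of the five lines meeting both, and the divisor of $\lambda_i-\lambda_j$ is cut out by these five lines. It follows that $\deg A=10$ and that the differences have no common zero. We have obtained a morphism $\cC\to\PP(T_pV)$ under which $\OO(1)$ pulls back to $A$. Since $A$ is very ample and $h^0(A)=8$, it remains to show that the image spans $T_pV$.

Fix $k$. Let $\Gamma$ be the fibre of $\pi_k$ through $x$, and let $y\ne y'$ be the points of $\Gamma\cap E_k$. Both belong to $\cC$. For the ten lines $E_i$ meeting $E_k$, the space $\tau_i$ at $y$ and at $y'$ is tangent to $E_k$. Hence the directions of $\ell_y$ and $\ell_{y'}$ lie in the subspace $\Lambda\subset T_pV$ on which the ten corresponding coordinates are equal. These directions are distinct. Indeed, the extension of $\pi$ to $\ell_y$ sends the common zero of those ten coordinates to $y'$, and the extension to $\ell_{y'}$ sends it to $y$.

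The map $\pi_k\circ\pi$ is a ratio of quadratic monomials in these ten coordinates, so $d\pi(\Lambda)\subset T_x\Gamma$. The kernel of $d\pi$ consists of the vectors $(\gamma\cdot E_i)_i$ with $\gamma\in\Pic\overline X\otimes\CC$. Only the multiples of the class of $\Gamma$ are orthogonal to all ten lines, so $\Lambda\cap\ker d\pi$ is spanned by $(E_k\cdot E_i)_i$. Therefore $\Lambda$ has dimension $2$, is spanned by our two directions, and maps onto $T_x\Gamma$. As $k$ varies, the spaces $\Lambda$ span $T_pV$.
\end{proof}

\section{The proof of Theorem \ref{thm:weyl}}\label{sec:proof}

We now determine the parameters with which Lemma \ref{lem:det} applies to $V$.

\begin{lemma}[The mean order]\label{lem:order}
The variety $V$ has mean order at least $60/31$.
\end{lemma}

\begin{proof}
By semicontinuity it is enough to consider a very general point $p\in V(\CC)$. Let $f\in R_n(V)$ have order $m$ at $p$ and order $\mu$ along a general line $\ell$ from Lemma \ref{lem:lines}. We argue as in \cite{Nakamaye}. Since $p$ is very general, the normal bundle $\mathcal N$ of $\ell$ in $V^\circ$ is globally generated. The leading term of $f$ along $\ell$ is a nonzero section of $\mathrm{Sym}^\mu\mathcal N^\vee\otimes\OO(n)$, which is a sum of line bundles of degree at most $n$. This section vanishes to order at least $m-\mu$ at $p$, and so $\mu\ge m-n$.

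Hence the leading form of $f$ at $p$ is a form of degree $m$ on $\PP^7$ that vanishes to order at least $m-n$ along $\cC$. On the blow-up of $\PP^7$ along $\cC$, let $L$ be the hyperplane class and $\mathsf E$ the exceptional divisor. Let $v(t)$ be the volume of $tL-(t-1)_+\mathsf E$. Filtering by the order at $p$ and using \eqref{eq:degree}, we obtain
\[
\dim\{f\in R_n(V):\ord_pf\ge tn\}\ge\frac{n^8}{8!}\big(g(t)-o(1)\big),\qquad g(t):=372-8\int_0^tv(u)\,du.
\]

As $10\ge2\cdot3+2$, the ideal of $\cC$ is generated by quadrics \cite{SD}. So our divisor is nef for $t\le2$. The normal bundle of $\cC$ has degree $8\cdot10+4=84$, and therefore
\[
v(t)=t^7-70\,t(t-1)_+^6+84(t-1)_+^7\qquad(0\le t\le2).
\]
In this range $g(t)=372-t^8+80(t-1)_+^7-14(t-1)_+^8$. In particular $g(2)=182$ and $\int_0^2g=6260/9$.

We have $v(2)=72$, and the left derivative of $v$ at $2$ is $126$. For $t\ge1$ the function $v^{1/7}$ is concave as long as it is positive \cite[Theorem 11.4.9]{Laz}. For $t\ge2$ this gives
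\[
v(t)\le72\Big(\frac{t+2}4\Big)^7,\qquad g(t)\ge470-288\Big(\frac{t+2}4\Big)^8.
\]
Consequently
\[
\int_0^{9/4}g(t)\,dt\ge\frac{6260}9+\frac{470}4-128\Big(\Big(\frac{17}{16}\Big)^9-1\Big)>720.
\]
The lemma follows, since $720/372=60/31$.
\end{proof}

The \emph{support} of a point, or of an irreducible subvariety, is the set of lines $E_i$ for which $e_i$ does not vanish identically on it.

\begin{lemma}[Subvarieties of a fibre]\label{lem:fibre}
Let $K'$ be an extension of $K$ in which $K$ is algebraically closed, and let $x\in U(K')$. Let $F$ be the closure in $V$ of a reduced subscheme of $\pi^{-1}(x)$ that is defined over $K'$ and has pure dimension $k\ge1$. Then $\deg F\ge18$. Moreover $\deg F\ge72$ if $k\ge2$, and $\deg F\ge216$ if $k\ge3$.
\end{lemma}

\begin{proof}
The closure of $\pi^{-1}(x)$ is the toric variety attached to the $27$ classes $E_i$. The support of each of its points is therefore the vertex set of a face of their convex hull. The proper faces are the sets of lines orthogonal to a nonzero nef class, and they are of two kinds.
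\begin{itemize}
\item There are $27$ cross-polytopes, each formed by the ten components of the singular fibres of a conic bundle. Their stabilizers are copies of $W(D_5)$.
\item There are simplices formed by $1,2,\dots,6$ mutually skew lines. Their orbits under $W(E_6)$ have sizes $27$, $216$, $720$, $1080$, $432+216$ and $72$. A simplex with six vertices is a \emph{sixer}, and has stabilizer $S_6$.
\end{itemize}
The facets are the cross-polytopes and the sixers. The Galois group of $K'$ acts on the faces as $W(E_6)$.

Let $Z$ be a closed subset of pure positive dimension whose geometric components all have support $\Phi$. For a proper face $\Psi$ of $\Phi$, let $Z_\Psi$ be the union of the irreducible subvarieties of codimension one in $Z$ that have support $\Psi$. We say that $\Psi$ \emph{occurs} if $Z_\Psi\ne\emptyset$. Some face always occurs, and such a face has at least $\dim Z$ vertices. Below, $Z$ is always stable under the relevant stabilizer in the Galois group, so $\deg Z_\Psi$ is constant on orbits of faces. We use three observations.

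\smallskip
(a) For a vertex $E_i$ of $\Phi$, intersecting with $e_i=0$ gives $\deg Z\ge\sum_{\Psi\not\ni E_i}\deg Z_\Psi$. Suppose in particular that $\Phi$ is a simplex on five or six vertices, on which the stabilizer acts as the full symmetric group. Then either a facet of $\Phi$ occurs or $\deg Z\ge4$.

\smallskip
(b) Suppose that the support of some point of $Z$ is a face $\Xi$ of codimension two in $\Phi$, lying in the facets $\Psi_1$ and $\Psi_2$. Then either $\Xi$ occurs or both $\Psi_1$ and $\Psi_2$ occur. Indeed, take $E_i\in\Psi_2\smallsetminus\Xi$. A component of $Z\cap\{e_i=0\}$ through the point has support $\Xi$ or $\Psi_1$. The same holds with the facets exchanged.

\smallskip
(c) We have $\deg F\ge\sum_\Psi w_\Psi\deg F_\Psi$, where $w_\Psi=2/3$ for cross-polytopes and $w_\Psi=1$ for simplices. To see this, let $\Gamma$ be a prime divisor on the geometric normalization of $F$. Monomials in the $e_i$ with the same class are proportional on $F$. Hence $\ord_\Gamma e_i=\gamma\cdot E_i$ for all $i$, for some nef class $\gamma=\gamma_\Gamma\in\Pic\overline X$. Since $\sum E_i=-9K_X$, averaging the divisors of the $e_i$ gives $\deg F=\frac13\sum_\Gamma\deg\gamma_\Gamma\deg\Gamma$. A nonzero nef class has degree at least $3$, unless it is the class of a conic.

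\smallskip
Every orbit of proper faces has at least $27$ elements, so (c) gives $\deg F\ge18$.

Let $k\ge2$. If a face other than a facet occurs, then $\deg F\ge216$ by (c), so assume that only facets occur. In a cross-polytope, the faces with $1,2,3,4$ vertices form single $W(D_5)$-orbits, of which $9,32,56,48$ members omit a given vertex. Its facets, which have five vertices and stabilizer $S_5$, form two orbits, and $8$ members of each omit a given vertex. Adjacent facets lie in different orbits. By (a), we have $\deg F_\Psi\ge8$ for any cross-polytope $\Psi$ that occurs. Thus (c) gives $\deg F\ge\min\{18\cdot8,72\}=72$.

Finally let $k\ge3$. If a sixer $\Psi$ occurs, then by (a) either $\deg F\ge72\cdot4$, or $F_\Psi$ contains a point supported on five lines of $\Psi$. The other facet containing these five lines is a cross-polytope, which then occurs by (b). So we may assume that a cross-polytope $\Psi$ occurs, and it suffices to show that $Z:=F_\Psi$ has degree at least $16$.

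Since $\dim Z\ge2$, this follows from (a) unless only facets of $\Psi$ occur in $Z$. Let $\Psi'$ be one of them. Then $Z_{\Psi'}$ has positive dimension. If its degree is at least $4$, then $\deg Z\ge32$. Otherwise it contains a point supported on four lines. By (b), both orbits of facets then occur in $Z$, and $\deg Z\ge16$.
\end{proof}

\begin{lemma}[Degrees of subvarieties]\label{lem:degrees}
Let $Y\subset V$ be a $K$-variety of dimension $j$ that meets $V_0$. Then $\deg Y\ge d_j$, where
\[
(d_2,d_3,d_4,d_5,d_6,d_7)=(4,\,9,\,36,\,108,\,108,\,372).
\]
\end{lemma}

\begin{proof}
The case $j=7$ follows from \eqref{eq:degree}, because the Cox ring is factorial.

Let $F$ be the closure of the generic fibre of $Y\cap V_0$ over its image in $U$. Then $\dim F\ge j-2$. The image is geometrically integral, so Lemma \ref{lem:fibre} applies whenever $\dim F\ge1$.

We claim that $\deg Y\ge\frac12\deg F$. This is clear if the image is a point. The preimage of each fibre of $\pi_i$ is cut out on $V^\circ$ by a quadric. If the image is a curve, choose $\pi_i$ non-constant on it, and B\'ezout's inequality gives $2\deg Y\ge\deg F$. If the image is dense, take two intersecting lines $E_i$ and $E_{i'}$. General fibres of $\pi_i$ and $\pi_{i'}$ meet in two general points, whence $4\deg Y\ge2\deg F$. This proves the claim, and with it the lemma unless $Y$ is a surface dominating $X$.

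In that case, let $Z:=Y\smallsetminus V^\circ$. For skew lines $E_i$ and $E_{i'}$, the nonempty set $Y\cap\{e_i=e_{i'}=0\}$ lies in $Z$. The support of each geometric component of $Z$ is a nonempty proper subset of the lines. The only subgroups of $W(E_6)$ of index less than $27$ have index at most $2$ and act transitively on the lines. So each component of $Z$ has at least $27$ conjugates.

The coordinates of $\PP^3$ are cubic forms vanishing on $Z$. If $Z$ contains a curve, we deduce that $3\deg Y\ge27$. If $Z$ is finite, two general linear combinations of these forms vanish on $Z$ and at three or more isolated points of $Y\cap V^\circ$. Then $9\deg Y\ge30$. In both cases $\deg Y\ge4$.
\end{proof}

It remains to deal with lines. By Lemma \ref{lem:fibre}, a line in $V$ that is defined over $K$ and meets $V_0$ does not lie in the closure of a fibre. Its image in $X$ is thus a rational curve over $K$ of degree at most $3$. As $\Pic X=\ZZ K_X$, this curve is a geometrically integral plane section with a unique singular point $y\in X(K)$. We denote such a tangent plane section by $C_y$. The following saving, which comes from the height of the curve, is of the kind found by Ellenberg and Venkatesh \cite{EV}.

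\begin{lemma}[Tangent plane sections]\label{lem:tangent}
The number of $K$-points of height at most $B$ on a geometrically integral curve $C_y$ is
\[
\ll B^\epsilon\big(1+(B/H(y))^{2/3}\big).
\]
\end{lemma}

\begin{proof}
Let $G$ be the cubic form defining $X$. The tangent plane $a=\nabla G(y)$ has height $H(a)\asymp H(y)^2$. Fix four independent rational points outside $X$, and project from one of them, say $o$, for which $a(o)\ne0$. This identifies $C_y$ with the plane cubic
\[
f(u):=G\big(a(o)u-a(u)o\big)=0,
\]
where $u$ runs over a fixed plane not containing $o$. It multiplies heights of points by $O(1)$. The coefficients of $f$ are cubic forms in $a$ without a common zero, so $H(f)\asymp H(y)^6$. We may assume that $H(f)\le B^{O(1)}$, since ten points determine $f$.

Fix a large $n$, and take $3n$ of our points in a residue class at which $\ppp$ is good. Suppose that they impose independent conditions on forms of degree $n$. Then the forms vanishing at these points are exactly the multiples of $f$, and this subspace has height $\asymp H(f)^{(n-1)(n-2)/2}$. Its Pl\"ucker coordinates are proportional, up to sign, to the maximal minors in Lemma \ref{lem:local}. Hence
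\[
H(f)^{n^2/2-O(n)}\,\N\ppp^{9n^2/2-O(n)}\ll_n B^{3n^2}.
\]
For large $n$ and $B$ this is impossible if $\N\ppp\ge z:=B^\epsilon(1+B^{2/3}H(f)^{-1/9})$. For such $\ppp$, the points in the class lie on a curve of degree $n$ not containing the cubic, so there are at most $3n$ of them.

At each nonsingular point of height $O(B)$, only $O(1)$ primes with norm in $[z,2z]$ are bad. Using a fixed number of such primes, we find $O(z)$ points in all.
\end{proof}

We can now conclude. Put
\[
\alpha:=\limsup_{B\to\infty}\frac{\log N_{K,H}(U,B)}{\log B}\le4.
\]
We must show that $\alpha\le\theta$, and we may assume that $\alpha>1$. Fix a small $\epsilon>0$, and let $B$ run through a sequence on which $N_{K,H}(U,B)=B^{\alpha+o(1)}$.

By Lemma \ref{lem:tangent}, a geometrically integral curve $C_y$ with more than $B^\epsilon$ points of height at most $B$ has $H(y)\le B^{1-\epsilon}$. Summing over dyadic ranges of $H(y)$, we see that these curves contain at most
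\[
B^{o(1)}\max_{1\le Q\le B^{1-\epsilon}}Q^\alpha(B/Q)^{2/3}=B^{\alpha-\epsilon(\alpha-2/3)+o(1)}
\]
such points altogether. We discard these points, which leaves $B^{\alpha+o(1)}$ others.

Next retain each remaining point independently with probability $B^{-2\epsilon}$. Only $B^{O(1)}$ curves $C_y$ contain four or more of our points, and each of them retains $t$ points with probability at most $B^{-\epsilon t}$. Taking $t$ to be a large constant, we obtain at least $B^{\alpha-3\epsilon}$ points, of which $O(1)$ lie on any geometrically integral $C_y$.

Choose one lift of each point by Lemma \ref{lem:heights}. Along a subsequence, a positive proportion of the lifts lie on the same variety $V$. They form a set $\cS\subset V_0(K)$ of at least $P^{3\alpha-10\epsilon}$ points of height at most $P\asymp B^{1/3}$, and every line in $V$ contains $O(1)$ of them.

By Lemmas \ref{lem:order} and \ref{lem:degrees}, we may apply Lemma \ref{lem:det} with
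\[
r=8,\qquad\sigma=\frac{60}{31},\qquad D_1=D_2=D_3=2,\qquad D_4=\dots=D_7=D:=\frac{9\sigma}8=\frac{135}{62},
\]
since $D^4<23$, $D^5<49$, $D^6<107$ and $D^7<233$. Put
\[
s:=q_1+\dots+q_8=8q_8+\sum_{j<8}j\delta_j,\qquad w:=\delta_1+2\delta_2+3\delta_3.
\]
Then $3\alpha-10\epsilon\le s\le w+8q_4$. Inequality \eqref{eq:top} reads $D(s-w)+2w\le9$, that is,
\begin{equation}\label{eq:final}
s\le\frac{62}{15}+\frac{11}{135}\,w.
\end{equation}
If $w\le1/2$, this gives $s<4.18$.

If $w>1/2$, let $k\le3$ be the largest index with $\delta_k>0$. Inequality \eqref{eq:face} gives $w\le\frac12+k(\frac12-q_4)$. Hence $q_4<1/2$ and
\[
w\le2-3q_4\le2-\tfrac38(s-w),
\]
so that $5w\le16-3s$. Substituting this into \eqref{eq:final} yields $708s\le2966$.

In both cases $3\alpha-10\epsilon\le1483/354$. Letting $\epsilon\to0$, we obtain $\alpha\le1483/1062$, which proves Theorem \ref{thm:weyl}.\qed

\end{document}
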